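# An exact and sharply optimal test for the equality of spectral density operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We test whether two independent stationary time series with values in a Hilbert space have the same second-order structure. We construct a test that needs no choice of bandwidth and has three properties. For Gaussian series its level is guaranteed in finite samples, with no assumption on the spectrum. It attains the adaptive minimax detection boundary, including the exact constant, for every Sobolev smoothness $s>1/4$. Its level and power persist asymptotically for nonlinear, non-Gaussian series. We also determine the exact minimax power when the smoothness is known.

## 1. Introduction

Let $X$ and $Y$ be independent centred stationary processes in a real separable Hilbert space $H$, observed at times $1,\dots,T$. The hypothesis $H_0$ is that their autocovariance operators agree at all lags.

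### Previous results

Leucht, Paparoditis, Rademacher and Sapatinas [15] test $H_0$ by the integrated squared Hilbert–Schmidt distance between two spectral estimates. They prove asymptotic normality for Gaussian linear processes and bandwidths $T^{-\nu}$ with $1/4<\nu<1/2$. They also prove asymptotic validity of a bootstrap and consistency against fixed alternatives. Related functional work treats projection tests [22], relevant differences [5] and the bootstrap for spectral means [19]. In finite dimensions there are periodogram tests [4, 7], $L^2$ tests [6, 8] and randomization tests [14]. The level guarantees of all these procedures are asymptotic.

The strongest optimality result I know for the two-sample problem is that of Nadin, Krivobokova and Enikeeva [17]. They obtain the separation rate $T^{-2s/(4s+1)}$ for scalar Gaussian series, possibly of unequal lengths. Both spectral densities must be bounded below and Hölder of order $s\ge1/2$. The level is asymptotic, the constant is not identified, and the bandwidth in their theorem depends on the smoothness.

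Sharp constants are known for scalar *one-sample* Gaussian problems with known smoothness (Ermakov [10], Butucea and Zgheib [2]). Adaptive one-sample rates follow from asymptotic equivalence [11]. The model for such results is the Gaussian sequence theory of [9, 13, 21].

### What is new

1. **Finite-sample validity (Theorem 1).** We give an exact p-value for all stationary Gaussian processes, including those with long memory or singular spectra. One test built from it is consistent against every ergodic Gaussian alternative.
2. **The exact detection boundary (Theorem 2).** We find the minimax power for known smoothness and the sharp boundary for unknown smoothness. Our tests attain both without knowing the average spectrum, which need not even be continuous. The lower bounds hold for tests that do know it.
3. **Nonlinear processes (Theorem 3).** Level and power carry over under a dependence condition that contains the assumptions of [15]. All bandwidths $T^{-\nu}$ with $0<\nu<1$ are covered.

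To my knowledge, Theorems 1 and 2 are new even for $H=\mathbb R$.

The p-value combines three known ideas: the sum-and-difference transformation of Pitman and Morgan [16], time-shift tests of independence (see Harris [12]), and the exchangeable construction of Besag and Clifford [1]. Its validity has a short proof. The main work is to show that this validity costs no power and that the test is robust to non-Gaussianity.

## 2. The tests and the theorems

We write $|\cdot|$ for Hilbert norms, including the Hilbert–Schmidt norm, and $\|\cdot\|_p$ for $L^p$ norms of random elements. Put
$$R^X_h=E[X_{t+h}\otimes X_t],\qquad R_h=\tfrac12(R^X_h+R^Y_h),\qquad \Delta_h=R^X_h-R^Y_h .$$
Let $\int_{\mathbb T}$ denote the average over $\lambda\in(-\pi,\pi]$. Spectral densities, when they exist, are normalised by $R_h=\int_{\mathbb T}F_\lambda e^{ih\lambda}$. Thus $F=(F^X+F^Y)/2$, and
$$\|\Delta\|^2:=\sum_{h\in\mathbb Z}|\Delta_h|^2=\int_{\mathbb T}|F^X_\lambda-F^Y_\lambda|^2 .$$

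### The p-value

Set $S=(X+Y)/\sqrt2$, $D=(X-Y)/\sqrt2$ and $Z=(S,D)$. Take integers $1\le m\le K<T/3$ and put $n=T-3K$. Except in the first assertion of Theorem 1, we take $K=\lfloor T/\log T\rfloor$ and $T\ge100$.

A *window* is a nonincreasing function $w:[0,\infty)\to[0,1]$ that vanishes on $[1,\infty)$. Put $v_0=w(0)$ and $v_h=2w(h/m)$ for $h\ge1$. For $|k|\le K$ define
$$\hat\Delta^k_h=\frac1n\sum_{t=K+1}^{K+n}\big(S_{t+h}\otimes D_{t+k}+D_{t+h+k}\otimes S_t\big),\qquad Q^k=n\sum_{h=0}^{m-1}v_h|\hat\Delta_h^k|^2 .$$
Then $\hat\Delta^0_h$ is the difference of the sample autocovariances of $X$ and $Y$. By Parseval's identity, $Q^0$ is the lag-window version of the statistic of [15], with bandwidth $1/m$.

Draw $j_0,\dots,j_B$ independently and uniformly from $\{0,\dots,K\}$, and put $k_b=j_b-j_0$. The p-value is
$$p=\frac{1+\#\{1\le b\le B:\ Q^{k_b}\ge Q^0\}}{B+1}.$$

### Three tests

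Fix $\alpha\in(0,1)$. Let $w_s(x)=(1-x^{2s})_+$ and $\omega=e^{\sqrt{\log T}}$.

- The **single-window test** $\psi_{m,w}$ rejects if $p\le\alpha$. In asymptotic statements we take $B\to\infty$ with $B\le\log^2T$.
- The **adaptive test** $\psi^*$ uses the set $\mathcal M$ of integers $\lceil\omega(1+1/\log\log T)^j\rceil$, $j\ge0$, that are at most $T/\omega$. For $m\in\mathcal M$ it uses
$$w=w_{s(m)},\qquad s(m)=\frac{\log T}{2\log m}-\frac14,\qquad B=\lceil\#\mathcal M/\alpha\rceil .$$
It rejects if $Q^0>\max_{b\ge1}Q^{k_b}$ for some $m\in\mathcal M$.
- The **omnibus test** $\psi^\circ$ applies the same rejection rule to $m=1,\dots,K$, with $w=1_{[0,1)}$ and $B=\lceil2m^2/\alpha\rceil$.

**Theorem 1.** Let $X$ and $Y$ be Gaussian.

(a) Under $H_0$, $P(p\le\alpha)\le\alpha$ for all $T,K,m,w,B$. If ties are broken at random, $p$ is exactly uniform on $\{1/(B+1),\dots,1\}$. All three tests have level $\alpha$.

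(b) If $X$ and $Y$ are ergodic and $H_0$ fails, the power of $\psi^\circ$ tends to one.

Some distributional assumption is necessary in (a). Take independent copies $X',Y'$ of any pair $X,Y$, and independent Bernoulli($\epsilon$) variables $\xi,\xi'$. The pair $(X+\epsilon^{-1/2}\xi Y',\ Y+\epsilon^{-1/2}\xi'X')$ satisfies $H_0$ and equals $(X,Y)$ with probability at least $1-2\epsilon$. So a test valid for all stationary processes has power at most $\alpha$.

### Optimality

Fix a spectral density $F\ne0$ with $\operatorname{tr}F_\lambda\le M$ almost everywhere, and put
$$V=V(F)=\int_{\mathbb T}|F_\lambda|^4 .$$
Let $\mathcal G(F)$ be the set of Gaussian pairs with average spectral density $F$. Let $P_0$ be its unique member that satisfies $H_0$. The alternatives are
$$\mathcal A(s,L,\rho)=\Big\{P\in\mathcal G(F):\ \sum_h|h|^{2s}|\Delta_h|^2\le L^2,\ \ \|\Delta\|\ge\rho\Big\}.$$
Define
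$$\rho_T(s,L,u)=\left(\frac{16(4s+1)^{1+1/(2s)}}{2s+1}\cdot\frac{L^{1/s}\,V\,u^2}{T^2}\right)^{s/(4s+1)},\qquad m_*=\left(\frac{(4s+1)L^2}{\rho^2}\right)^{1/(2s)} .$$

Call $F$ *regular* if $cR_0\preceq F_\lambda\preceq CR_0$ almost everywhere for some $0<c<C$. This is the operator form of being bounded above and below. It is used only for the lower bounds.

**Theorem 2.** Fix $L>0$, and let $\Phi$ be the standard normal distribution function, with $\Phi(z_{1-\alpha})=1-\alpha$.

(a) Fix $s>1/4$ and $u>0$. Put $\rho=\rho_T(s,L,u)$ and $m=\lceil m_*\rceil$. Then
$$\liminf_{T\to\infty}\ \inf_{P\in\mathcal A(s,L,\rho)}E_P\psi_{m,w_s}\ \ge\ \Phi(u-z_{1-\alpha}).$$
If $F$ is regular, all tests $\psi_T$ with $\limsup E_0\psi_T\le\alpha$ satisfy
$$\limsup_{T\to\infty}\ \inf_{P\in\mathcal A(s,L,\rho)}E_P\psi_T\ \le\ \Phi(u-z_{1-\alpha}).$$

(b) Fix $1/4<s_1<s_2$, and for $c>0$ put
$$\mathcal A_c=\bigcup_{s_1\le s\le s_2}\mathcal A\Big(s,L,\rho_T\big(s,L,c\sqrt{2\log\log T}\big)\Big).$$
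If $c>1$, then $\inf_{\mathcal A_c}E_P\psi^*\to1$. If $c<1$ and $F$ is regular, all tests satisfy $\inf_{\mathcal A_c}E_P\psi_T\le E_0\psi_T+o(1)$.

In particular, the Hilbert–Schmidt distance proposed in [15] is exactly minimax once the window is chosen correctly. No projection or standardisation improves its worst-case asymptotic power on these classes.

### Nonlinear processes

Call $(m,w)$ *admissible* if $\omega\le m\le T/\omega$ and $\int_0^1w^2\ge c_0$, where $c_0\in(0,1/6]$ is fixed. The pairs used in Theorem 2 are admissible for large $T$. Put
$$\sigma^2=32\,mV\int_0^1w^2 .$$

Suppose that $Z_t=\mathcal H((e_{t+i})_{i\in\mathbb Z})$ for a measurable map $\mathcal H$ and i.i.d. innovations $e_i$. For a function $W$ of the innovations, let $W^{(i)}$ be obtained by replacing $e_i$ with an independent copy. Put $\nabla_iW=W-W^{(i)}$. Following Wu [23], set $\vartheta_j=\|\nabla_0Z_j\|_{12}$.

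Let $\mathcal N(F,\Theta)$ be the set of such pairs $(X,Y)$ with average spectral density $F$ and
$$\sum_j(1+|j|)\vartheta_j\le\Theta .$$
This condition itself implies that $\operatorname{tr}F$ is bounded. The linear processes of [15] satisfy it, also when their Gaussian innovations are replaced by any with twelve moments.

**Theorem 3.** Fix $F\neq0$ and $\Theta<\infty$.

(a) Let a pair in $\mathcal N(F,\Theta)$ satisfy $H_0$. For admissible $(m,w)$, we have $(Q^0-EQ^0)/\sigma\Rightarrow N(0,1)$ and $E\psi_{m,w}\to\alpha$. Moreover, $E\psi^*\le\alpha+O((\log T)^{-A})$ for every $A$.

(b) The power guarantees for $\psi_{m,w_s}$ and $\psi^*$ in Theorem 2 hold with $\mathcal N(F,\Theta)$ in place of $\mathcal G(F)$.

**Conventions.** A sequence is *negligible* if it is $O((\log T)^{-A})$ for every $A$. The letter $\eta$ denotes a negligible sequence and $C$ a constant. Both may change from line to line. For admissible $m$, all positive powers of $1/m$ and $m/K$ are negligible. Estimates are uniform over admissible $(m,w)$ and over the class of processes considered.

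## 3. Proof of Theorem 1

Both $S$ and $D$ have autocovariance $R$, and
$$E[S_{t+h}\otimes D_t]=E[D_{t+h}\otimes S_t]=\tfrac12\Delta_h,\qquad E\hat\Delta^k_h=\tfrac12(\Delta_{h-k}+\Delta_{h+k}).\tag{1}$$

**Part (a).** Under $H_0$ the jointly Gaussian processes $S$ and $D$ are uncorrelated, hence independent. Put $D'_t=D_{t-j_0}$. Given $(j_0,\dots,j_B)$, the pair $(S,D')$ has the law of $(S,D)$, by stationarity. So $(S,D')$ is independent of $(j_0,\dots,j_B)$.

Now $Q^{k_b}$ is a fixed function of $(S_t,D'_{t+j_b})_{K<t\le T-K}$. Hence $Q^{k_0},\dots,Q^{k_B}$ are i.i.d. given $(S,D')$, and therefore exchangeable. This proves the claims about $p$. For $\psi^*$ and $\psi^\circ$, sum the bounds $1/(B+1)$ over $m$. ∎

This proof applies to any statistic of $(S_t,D_{t+k})_{K<t\le T-K}$. It also allows $X$ and $Y$ to have different unknown constant means.

**A covariance formula.** Let $A\boxtimes A'$ be the operator $x\otimes y\mapsto Ax\otimes A'y$, and let $\Pi$ be the flip $x\otimes y\mapsto y\otimes x$. Put $\phi_r=(1-|r|/n)_+$ and
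$$R[a,b]=\sum_r\phi_r\,R_{r+a}\boxtimes R_{r+b}.$$
Define $\Delta[a,b]$ in the same way. With $\kappa=k-k'$, Wick's formula gives
$$\begin{aligned}n\operatorname{Cov}(\hat\Delta^k_h,\hat\Delta^{k'}_{h'})={}&R[h-h',\kappa]+R[h-h'+\kappa,0]+\big(R[h,\kappa-h']+R[h+\kappa,-h']\big)\Pi\\&+\tfrac14\big(\Delta[h-h'-k',k]+\Delta[h-h'+k,-k']\big)\\&+\tfrac14\big(\Delta[h-k',k-h']+\Delta[h+k,-h'-k']\big)\Pi .\end{aligned}\tag{2}$$
To take traces, use $\operatorname{tr}(A\boxtimes A')=\operatorname{tr}A\operatorname{tr}A'$ and $\operatorname{tr}((A\boxtimes A')\Pi)=\operatorname{tr}(AA')$.

**Part (b).** By (2),
$$E|\hat\Delta^k_h-E\hat\Delta^k_h|^2\le\frac Cn\sum_{|r|\le T}\big\{(\operatorname{tr}R_r)^2+(\operatorname{tr}\Delta_r)^2+|R_r|^2+|\Delta_r|^2\big\}.$$
The spectral measures of an ergodic Gaussian process have no atoms. So the right side tends to zero by Wiener's lemma. For the Hilbert–Schmidt norms, apply the lemma to each matrix entry and use dominated convergence: the squared $(i,j)$ entry is at most $C(R_0)_{ii}(R_0)_{jj}$.

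Fix $m$ such that $\Delta_h\ne0$ for some $0\le h<m$. Then $Q^0/n$ tends in probability to a positive constant. For $b\ge1$ we have $P(k_b=k)\le1/(K+1)$, so (1) gives
$$EQ^{k_b}/n\le o(1)+\frac{Cm}K\sum_{|r|\le2K}|\Delta_r|^2\to0 .$$
Since $B$ is fixed for this $m$, the claim follows. ∎

## 4. The joint law of the statistic and its shifted copies

Define
$$\gamma=\frac{n\|\Delta\|^2}{\sigma},\qquad\gamma_w=\frac n\sigma\sum_{h\in\mathbb Z}w(|h|/m)|\Delta_h|^2,$$
$$\mu=2\sum_{h=0}^{m-1}v_h\sum_r\phi_r\big\{(\operatorname{tr}R_r)^2+\operatorname{tr}(R_{r+h}R_{r-h})\big\},\qquad U_b=\frac{Q^{k_b}-\mu}\sigma .$$
The tests depend only on the ordering of the $U_b$. Note that $\sigma\asymp\sqrt m$.

**Proposition 4.** Let the pair belong to $\mathcal G(F)$, let $(m,w)$ be admissible, and let $B\le\log^2T$. Then
$$U_0=\gamma_w+\zeta+N_0+r_0,\qquad U_b=N_b+r_b\quad(b\ge1),$$
with the following properties.

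(i) The constant $\zeta$ is nonnegative and vanishes under $H_0$. If $\dim H=d<\infty$, then $\zeta\le d\gamma m/n$.

(ii) $E|r_b|\le\eta(1+\gamma)$. Given the shifts, $N_b$ has mean zero and variance at most $C$.

(iii) Suppose that $\gamma\le\log^2T$. Condition on shifts $k_0,\dots,k_B$ that are pairwise at least $3m$ apart, an event of probability at least $1-\eta$. If $b\ne b'$ and $x^2+y^2=1$, then $xN_b+yN_{b'}$ is within $\eta$ in total variation of a centred normal law with variance $1+o(1)$.

*Proof.* Regard $Z$ as the vector $(Z_1,\dots,Z_T)$. The spectral density of $Z$ has trace at most $2M$. Hence the covariance operator $\Sigma$ of this vector satisfies
$$\|\Sigma\|_{\rm op}\le2M,\qquad E\Big|\sum_tc_tZ_t\Big|^2\le2M\sum_t|c_t|^2\quad(c_t\in\mathbb C).\tag{3}$$

**Step 1: decomposition.** Put
$$g^k=(\sqrt{v_h}\,E\hat\Delta^k_h)_{h<m},\qquad G^k=\big(\sqrt{nv_h}\,(\hat\Delta^k_h-E\hat\Delta^k_h)\big)_{h<m}.$$
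Then
$$Q^k=n|g^k|^2+2\sqrt n\,\langle g^k,G^k\rangle+|G^k|^2 .$$
Let $N_b$ be $(|G^k|^2-E|G^k|^2)/\sigma$ evaluated at $k=k_b$. Three contributions remain.

First, $n|g^0|^2/\sigma=\gamma_w$. By (1), $\sum_k|g^k|^2\le2m\|\Delta\|^2$. So $E\,n|g^{k_b}|^2/\sigma\le2\gamma m/K$ for $b\ge1$.

Second, $\langle g^k,G^k\rangle$ is a centred quadratic form in $Z$. Its coefficient operator has Hilbert–Schmidt norm at most $C|g^k|\le C\|\Delta\|$. By (3), the middle term divided by $\sigma$ has standard deviation at most
$$C\sqrt n\|\Delta\|/\sigma\le Cm^{-1/4}(1+\gamma).$$

Third, put $\tau_r=\operatorname{tr}\Delta_r$ and $\beta_k=\sum_r\phi_r\tau_{r-k}\tau_{r+k}$. Taking traces in (2) gives
$$E|G^k|^2=\mu+\tfrac12\beta_k\sum_hv_h+O(m\|\Delta\|^2)=O(m).\tag{4}$$
The error $O(m\|\Delta\|^2)$ divided by $\sigma$ is $O(\gamma m/n)$. Set $\zeta=\beta_0\sum_hv_h/(2\sigma)$. This satisfies (i), because $\tau_r^2\le d|\Delta_r|^2$.

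In infinite dimensions $\beta_k$ is not controlled by $\|\Delta\|^2$, so we average over the shift. The $\tau_r$ are the Fourier coefficients of a function bounded by $2M$. For fixed $x$, the number $|\sum_re^{irx}\tau_{r-k}\tau_{r+k}|$ is therefore the modulus of the $2k$-th Fourier coefficient of a function bounded by $4M^2$. Also, $\phi_r$ is the average of $e^{irx}$ under the Fejér probability density. Parseval's identity and Jensen's inequality give $\sum_k\beta_k^2\le C$. Thus
$$E\,m|\beta_{k_b}|/\sigma\le C\sqrt{m/K}\qquad(b\ge1).$$
This proves the bound on $r_b$.

**Step 2: derivatives.** View $G=G^k$ as a quadratic function of $Z$. We claim that
$$\sup_{|z|=1}E|G'[z]|^2\le\frac{Cm}n,\qquad\|G''\|_{\rm op}\le C\sqrt{\frac mn},\qquad\big\|\,\|G'\|_{\rm op}\big\|_8\le C\sqrt{\log T}.\tag{5}$$
The $h$-th coordinate of $G'[z]$ is a sum of four terms. Each is $\sqrt{v_h/n}$ times a cross-correlation, at lag $h\pm k$, of a component of $z$ with a component of $Z$. The first bound follows from (3), applied to each coordinate of $z$. The second follows from the Cauchy–Schwarz inequality.

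For the third, Parseval's identity in $h$ gives $|G'[z]|\le Cn^{-1/2}|z|\,\Omega$, where
$$\Omega=\max_I\sup_\lambda\Big|\sum_{t\in I}Z_te^{it\lambda}\Big|$$
and $I$ runs over subintervals of $[1,T]$. By Bernstein's inequality for trigonometric polynomials, the supremum is at most twice the maximum over $7T$ equally spaced frequencies. By (3), each sum is a Gaussian vector with second moment $O(T)$, so its norm is sub-Gaussian at scale $\sqrt T$. Hence $\|\Omega\|_8\le C\sqrt{T\log T}$, which proves (5).

**Step 3: covariances.** Write $Z=\Sigma^{1/2}\xi$ with $\xi$ a standard Gaussian sequence. Write the scalar coordinates of $G^k$ and $G^{k'}$ as centred quadratic forms in $\xi$, with symmetric operators $A_i$ and $A'_j$. Then
$$\operatorname{cum}(G^k_i,G^k_i,G^{k'}_j,G^{k'}_j)=32\operatorname{tr}(A_i^2A_j'^2)+16\operatorname{tr}(A_iA'_jA_iA'_j),$$
which has modulus at most $48\operatorname{tr}(A_i^2A_j'^2)$. By (5), $\|\sum_iA_i^2\|_{\rm op}\le Cm/n$. By (4), $\operatorname{tr}\sum_jA_j'^2\le Cm$. Summing over $i$ and $j$ gives
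$$\operatorname{Cov}(|G^k|^2,|G^{k'}|^2)=2|\operatorname{Cov}(G^k,G^{k'})|^2+O(m^2/n).\tag{6}$$

For any square-summable sequence of operators $W_r$, Parseval's identity gives
$$\sum_a\Big|\sum_rR_{r+a}\boxtimes W_r\Big|^2\le C\sum_r|W_r|^2,\tag{7}$$
and the same holds with $\Delta$ in place of $R$. In every term of (2), $h$ occurs only in the first argument. Sum over $h$ by (7), and then over $h'$. This shows that (6) is $O(m)$, which completes (ii). It also shows that the $\Delta$-terms of $\operatorname{Cov}(G^k,G^{k'})$ have squared norm $O(m\|\Delta\|^2)$. This is $o(m)$ when $\gamma\le\log^2T$.

Put $\Psi_a=\sum_rR_{r+a}\boxtimes R_r$. These are the Fourier coefficients of $F_\lambda\boxtimes F_{-\lambda}$, so $\sum_a|\Psi_a|^2=V$. By (7), uniformly in $|b|\le3K$,
$$\sum_a|R[a,b]-\Psi_{a-b}|^2\le C\sum_r(1-\phi_{r-b})^2|R_r|^2\to0 .$$
Up to an error of total squared norm $o(m)$, the right side of (2) therefore equals
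$$\Psi_{h-h'-\kappa}+\Psi_{h-h'+\kappa}+(\Psi_{h+h'-\kappa}+\Psi_{h+h'+\kappa})\Pi .$$

If $|\kappa|\ge3m$, the total squared norm of these blocks is at most $Cm\sum_{|a|\ge m}|\Psi_a|^2=o(m)$.

If $\kappa=0$, we use $\sum_{h,h'}|\Psi_{h+h'}|^2=o(m)$. Monotonicity of $w$ gives $\sum_hv_hv_{h+a}=4m\int w^2+O(1+|a|)$. Hence
$$|\operatorname{Cov}(G^k,G^k)|^2=16mV\int w^2+o(m).$$
By (6), the $N_b$ have variances $1+o(1)$ and covariances $o(1)$.

**Step 4: normal approximation.** We use the second-order Poincaré inequality [3, 18]. For a polynomial $W$ in a Gaussian vector with covariance $\Sigma$, it states that
$$d_{\rm TV}\big(W,\,N(EW,\operatorname{Var}W)\big)\le C\,\|\Sigma\|_{\rm op}^{3/2}\,\frac{\|W'\|_4\ \big\|\,\|W''\|_{\rm op}\big\|_4}{\operatorname{Var}W}.$$
Take $W=x|G^k|^2+y|G^{k'}|^2$, whose variance is of order $m$. By (4) and Gaussian hypercontractivity, $\|G\|_8\le C\sqrt m$. So (5) bounds the two norms in the numerator by $C\sqrt{m\log T}$ and $C(\log T+m/\sqrt n)$. The distance is at most $C(\log T)^{3/2}(m^{-1/2}+\sqrt{m/n})$, which is negligible. ∎

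## 5. Proof of the power guarantees in Theorem 2

Direct integration over $[0,1]$ gives
$$\int w_s=\frac{2s}{2s+1},\qquad\frac{\int x^{2s}w_s}{\int w_s}=\frac1{4s+1},\qquad\frac{\int w_s^2}{\int w_s}=\frac{4s}{4s+1}.\tag{8}$$
The relation $\rho=\rho_T(s,L,u)$ is therefore equivalent to
$$u=\frac{4s}{4s+1}\cdot\frac{T\rho^2}{(32\,m_*V\int w_s^2)^{1/2}}.\tag{9}$$
It implies $m_*\asymp(T/u)^{2/(4s+1)}$. On $\mathcal A(s,L,\rho)$,
$$\sum_hw_s(|h|/m_*)|\Delta_h|^2\ge\|\Delta\|^2-L^2m_*^{-2s}\ge\frac{4s}{4s+1}\|\Delta\|^2 .$$

In part (a) we have $m/m_*\to1$. In part (b), choose $m\in\mathcal M$ with $m/m_*\to1$, and consider only this scale. Then $s(m)\to s$ uniformly in $s\in[s_1,s_2]$. In both cases $\sup_h|w(|h|/m)-w_s(|h|/m_*)|\to0$. So for large $T$,
$$\gamma_w\ge(1-o(1))u,\qquad\gamma_w\ge\gamma/3 .\tag{10}$$

**Large signals: $\gamma>\log^2T$.** By Proposition 4(ii),
$$P\Big(\max_b(|N_b|+|r_b|)\ge\gamma/6\Big)\le C(B+1)(\gamma^{-2}+\eta)\to0 .$$
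Outside this event $U_0>\max_{b\ge1}U_b$, and the test rejects.

**Small signals: $\gamma\le\log^2T$.** Now $\max_b|r_b|\to0$ in probability.

In part (a), Proposition 4(iii) shows that each pair $(N_b,N_{b'})$ converges to two independent standard normal variables. By Chebyshev's inequality, the empirical distribution function of $U_1,\dots,U_B$ converges to $\Phi$ in probability at each point, and hence uniformly. Thus $p=1-\Phi(U_0)+o_P(1)$. Since $U_0\ge u+N_0+o_P(1)$, the claim follows.

In part (b), $B=(\log T)^{1+o(1)}$. Fix $1<c'<c$. Proposition 4(iii) gives
$$P\Big(\max_{b\ge1}N_b>c'\sqrt{2\log\log T}\Big)\le B\big\{(\log T)^{-c'^2+o(1)}+\eta\big\}\to0 .$$
By (10), $U_0\ge(c-o_P(1))\sqrt{2\log\log T}$. So $\psi^*$ rejects with probability tending to one. ∎

## 6. Proof of the lower bounds in Theorem 2

### 6.1 A least favourable mixture

In this subsection $H=\mathbb R^d$, and both $F$ and $F^{-1}$ are bounded. Let $s$ range over a compact subset of $(1/4,\infty)$, and let $C^{-1}\le u\le C\sqrt{\log\log T}$. Put $\rho=\rho_T(s,L,u)$, $m=\lceil m_*\rceil$ and $w=w_s$.

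**Lemma 5.** There is a mixture of laws in $\mathcal G(F)$, with likelihood ratio $\Lambda$ relative to $P_0$, such that the following hold uniformly.

(a) Its components satisfy $\|\Delta\|\sim\rho$, $\sum_h|h|^{2s}|\Delta_h|^2\sim L^2$ and $\gamma_w\sim u$.

(b) $E_0\Lambda^2\le e^{(1+o(1))u^2}$.

(c) If $u\to\infty$ and $\epsilon\in(0,1)$ is fixed, then $E_0[\Lambda^2;\,U_0\le(1+\epsilon)u]\le e^{(1/2+\epsilon)u^2}$ for large $T$.

(d) Two such mixtures with $m'\ge m\log T$ satisfy $E_0\Lambda\Lambda'\le1+o(1)$.

*Proof.* **Step 1: construction.** Let $f$ and $g$ be the Fejér means of $F$ and $F^{-1}$ of degree $\ell=\lfloor\log T\rfloor$. They are uniformly bounded and converge almost everywhere. Define $a>0$ by $2a^2mV\int w=\rho^2$. By (8) and (9),
$$u^2\sim\tfrac18\,a^4T^2mV\int w^2 .\tag{11}$$
For a vector $\theta=(\theta_1,\dots,\theta_m)$ of real $d\times d$ matrices, put
$$\Xi_\theta(\lambda)=a\sum_{j=1}^m\sqrt{w(j/m)}\,\big(\theta_je^{-ij\lambda}+\theta_j^\top e^{ij\lambda}\big),\qquad\delta_\theta=f\,\Xi_\theta f .$$
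Let $P_\theta$ be the Gaussian pair with spectral densities $F\pm\delta_\theta/2$, whenever these are positive. Give $\theta$ independent uniform entries in $\{-1,1\}$.

We use the following fact for $q=f$ and for $q=fgf$. Let $q_r$ be the Fourier coefficients of the linear map $x\mapsto q(\lambda)xq(\lambda)$ on matrices. Then
$$q_r=0\ \text{ for }|r|>6\ell,\qquad\sum_r|q_r|^2=V(q)\to V.\tag{12}$$

With $q=f$, it shows that $E_\theta|\Delta_h|^2=a^2\{Vw(|h|/m)+o(1)\}$ for $|h|>6\ell$. This expectation is always $O(a^2)$, and $\Delta_h=0$ for $|h|>2m$. So for $\chi(x)\in\{1,x^{2s},w(x)\}$,
$$E_\theta\sum_h\chi(|h|/m)|\Delta_h|^2\sim2a^2mV\int\chi w .$$
Each of these sums is a quadratic form in $md^2$ signs, with operator norm $O(a^2)$. Its variance is thus $O(a^4m)=O(\rho^4/m)$.

Let $\mathcal S$ be the set of $\theta$ for which all three forms are within $m^{-1/4}\rho^2$ of their means and
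$$\sup_\lambda|\delta_\theta(\lambda)|\le\epsilon_T:=Ca\sqrt{m\log T}.$$
Chebyshev's inequality, and Hoeffding's inequality on a frequency grid, show that $\mathcal S$ has probability at least $1-\eta$. By (11), $T\epsilon_T^4\le Cu^2m\log^2T/T$ is negligible. In particular $P_\theta$ is defined on $\mathcal S$.

Our mixture is that of $P_\theta$ given $\theta\in\mathcal S$. Part (a) follows from (8) and (9).

**Step 2: products of likelihood ratios.** Let $\mathsf T(\cdot)$ denote the $Td\times Td$ block Toeplitz matrix of a symbol. Put
$$J_\theta=\tfrac12\mathsf T(F)^{-1/2}\,\mathsf T(\delta_\theta)\,\mathsf T(F)^{-1/2},\qquad I(\theta,\theta')=\operatorname{tr}(J_\theta J_{\theta'}).$$
After whitening, the two samples have covariances $1\pm J_\theta$. On $\mathcal S$ we have $\|J_\theta\|_{\rm op}\le C\epsilon_T$. Let $\Lambda_\theta=dP_\theta/dP_0$. For $\theta,\theta'\in\mathcal S$, Gaussian integration gives
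$$E_0\Lambda_\theta\Lambda_{\theta'}=\det(1-J_\theta J_{\theta'})^{-1}=\exp\{I(\theta,\theta')+O(T\epsilon_T^4)\}.\tag{13}$$

The normalised measure $\Lambda_\theta\Lambda_{\theta'}P_0$ is Gaussian, with precision matrices $(1\pm J_\theta)^{-1}+(1\pm J_{\theta'})^{-1}-1$. These differ from $(1\pm J_{\theta+\theta'})^{-1}$ by $O(\epsilon_T^2)$ in operator norm. By Pinsker's inequality, this measure is within $C\sqrt T\epsilon_T^2$ of $P_{\theta+\theta'}$ in total variation. Thus for every event $\mathcal E$,
$$E_0[\Lambda_\theta\Lambda_{\theta'};\mathcal E]\le(1+\eta)\,e^{I(\theta,\theta')}\big(P_{\theta+\theta'}(\mathcal E)+\eta\big).\tag{14}$$

**Step 3: the information matrix.** Identify bilinear forms in $(\theta,\theta')$ with their matrices. We claim that
$$\|I\|_{\rm op}\le Ca^2T\to0,\qquad|I|^2\le(2+o(1))u^2 .\tag{15}$$
The first bound holds because $|\mathsf T(\delta_\theta)|\le Ca\sqrt T|\theta|$.

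For the second, put
$$I_y(\theta,\theta')=\tfrac14\operatorname{tr}\big(\mathsf T(\delta_\theta)\mathsf T(y)\mathsf T(\delta_{\theta'})\mathsf T(y)\big).$$
The symbol $\left(\begin{smallmatrix}F&1\\1&F^{-1}\end{smallmatrix}\right)$ is nonnegative, so $\mathsf T(F)^{-1}\preceq\mathsf T(F^{-1})$. Hence $0\preceq I\preceq I_{F^{-1}}$, and $|I|\le|I_{F^{-1}}|$.

We first replace $F^{-1}$ by $g$. We have $|\mathsf T(F^{-1}-g)|=o(\sqrt T)$. If $\theta$ is a coordinate vector, then $\|\mathsf T(\delta_\theta)\|_{\rm op}\le Ca$. If $|\theta'|=1$, then $|\mathsf T(\delta_{\theta'})|\le Ca\sqrt T$. So each row of $I_{F^{-1}}-I_g$ has norm $o(a^2T)$, and
$$|I_{F^{-1}}-I_g|=o(a^2T\sqrt m)=o(u).$$

Next we compare $I_g$ with $\bar I(\theta,\theta')=\frac T4\int_{\mathbb T}\operatorname{tr}(\delta_\theta g\,\delta_{\theta'}g)$. Take coordinate vectors at lags $j$ and $j'$. Both forms vanish unless $|j-j'|\le6\ell$. The diagonal blocks of the Toeplitz product equal $\int_{\mathbb T}\delta_\theta g\,\delta_{\theta'}g$, except for $O(m)$ boundary blocks of size $O(a^2)$. Hence
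$$|I_g-\bar I|\le Ca^2m\sqrt{m\ell}=o(u).$$

Finally, with $q=fgf$,
$$\bar I(\theta,\theta')=\frac{a^2T}2\sum_{j,j'}\sqrt{w(j/m)w(j'/m)}\,\big\langle\theta_j,\ q_{j-j'}\theta'_{j'}+q_{j+j'}\theta_{j'}'^{\top}\big\rangle .$$
By (12) and (11), $|\bar I|^2\sim\frac14a^4T^2mV\int w^2\sim2u^2$. This proves (15).

**Step 4: conclusion.** Let $\theta,\theta'$ be independent sign vectors. Using $\cosh x\le e^{x^2/2}$ twice, we may replace them by Gaussian vectors in the following upper bound. For $t\in\{1,2\}$,
$$Ee^{tI(\theta,\theta')}\le\det(1-t^2I^\top I)^{-1/2}\le\exp\{(1+o(1))t^2|I|^2/2\}.\tag{16}$$
With (13) and (15), this proves (b).

For (d), use the same argument with $\theta$ and $\theta'$ from the two constructions. The rectangular matrix $I$ has rank at most $md^2$ and operator norm at most $Caa'T$. So $|I|^2\le Cuu'\sqrt{m/m'}\to0$.

For (c), the cross term $\sum_hw(|h|/m)\langle\Delta_h(\theta),\Delta_h(\theta')\rangle$ has mean zero and variance $O(\rho^4/m)$. Its modulus exceeds $m^{-1/4}\rho^2$ with negligible probability. By (16) and the Cauchy–Schwarz inequality, such pairs contribute negligibly, since $e^{Cu^2}$ is at most a power of $\log T$.

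For all other pairs in $\mathcal S^2$, the law $P_{\theta+\theta'}$ has $\gamma_w\sim2u$ and $\gamma=O(u)$. Proposition 4 gives
$$P_{\theta+\theta'}\big(U_0\le(1+\epsilon)u\big)\le\exp\{-(1-\epsilon)^2u^2/2+o(u^2)\}+\eta .$$
Insert this in (14) and use (16). Part (c) follows because $1-(1-\epsilon)^2/2<1/2+\epsilon$. ∎

### 6.2 Reduction to finite dimensions

Let $F$ be regular. Restricting to the closed range of $R_0$, write $F=R_0^{1/2}\hat FR_0^{1/2}$ with $c\preceq\hat F\preceq C$. Let $H_d$ be the span of the first $d$ eigenvectors of $R_0$. Let $\hat F_d$ be the inverse of the compression of $\hat F^{-1}$ to $H_d$, extended by zero. In the complexified spaces,
$$\langle x,\hat F_dx\rangle=\sup_{y\in H_d}\big\{2\operatorname{Re}\langle x,y\rangle-\langle y,\hat F^{-1}y\rangle\big\}\ \uparrow\ \langle x,\hat Fx\rangle .$$
So $F_d=R_0^{1/2}\hat F_dR_0^{1/2}$ is bounded above and below on $H_d$, and $F_d\preceq F$. It converges to $F$ in trace norm at almost every frequency, so $V(F_d)\to V(F)$.

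Add independent Gaussian processes with spectral density $F-F_d$ to both series. This maps $\mathcal G(F_d)$ into $\mathcal G(F)$ and preserves $\Delta$. Lower bounds for randomised tests in $\mathcal G(F_d)$ therefore transfer to $\mathcal G(F)$.

Given $\rho=\rho_T(s,L,u)$, apply Lemma 5 to $F_d$ with separation $(1+\epsilon')\rho$ and Sobolev radius $L/(1+\epsilon')$. By Lemma 5(a), the components of the mixture are mapped into $\mathcal A(s,L,\rho)$ for large $T$. The parameter of this mixture is
$$u'=u\,(1+\epsilon')^{2+1/s}\sqrt{V(F)/V(F_d)} .$$
By the choice of $d$ and $\epsilon'$, we can make $u'/u$ as close to one as we wish.

### 6.3 Known smoothness

By Proposition 4, $U_0\Rightarrow N(0,1)$ under $P_0$ and $U_0\Rightarrow N(u',1)$ under the mixture. Let $N$ be standard normal and put $\Lambda_\infty=e^{u'N-u'^2/2}$. For bounded continuous $\chi$, Lemma 5(b) gives
$$\limsup E_0(\Lambda-\chi(U_0))^2\le e^{u'^2}-2E\chi(N+u')+E\chi(N)^2=E(\Lambda_\infty-\chi(N))^2 .$$
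The right side can be made arbitrarily small. Hence $E_0(\Lambda-y)_+\to E(\Lambda_\infty-y)_+$ for every $y>0$.

Every test satisfies $E_0\Lambda\psi_T\le yE_0\psi_T+E_0(\Lambda-y)_+$. With $y=e^{u'z_{1-\alpha}-u'^2/2}$, the upper limit of the right side is at most $\Phi(u'-z_{1-\alpha})$. Letting $u'\downarrow u$ proves part (a). ∎

### 6.4 Unknown smoothness

Choose $J\asymp\log T/\log\log T$ values of $s\in[s_1,s_2]$ whose exponents $2/(4s+1)$ are $2\log\log T/\log T$ apart. The corresponding values of $m$ differ by factors of at least $\log T$. Let $\Lambda_j$ be the likelihood ratios of the corresponding mixtures. Since $c<1$, we can arrange that $u'_j\le c'\sqrt{2\log\log T}$ for some $c'<1$.

Choose $\epsilon\in(0,1)$ with $(1+2\epsilon)c'^2<1$. Let $\mathcal E_j$ be the event that $U_0\le(1+\epsilon)u'_j$ at scale $j$, and put
$$\bar\Lambda=J^{-1}\sum_j\Lambda_j1_{\mathcal E_j}.$$
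Proposition 4 and Lemma 5(a) give $E_0\bar\Lambda\to1$. Lemma 5(c) and (d) give
$$E_0\bar\Lambda^2\le J^{-1}(\log T)^{(1+2\epsilon)c'^2}+1+o(1)=1+o(1).$$
So $E_0|\bar\Lambda-1|\to0$. The truncation removed mass $o(1)$, so the average of the $J$ mixtures is $o(1)$ from $P_0$ in total variation. This proves part (b). ∎

## 7. Proof of Theorem 3

We compare $Z$ with a Gaussian process $\tilde Z$ that has the same covariances, by Slepian–Stein interpolation (compare [20]).

Let $\mathcal F_i=\sigma(e_j:j\le i)$ and $\mathcal P_iW=E[\nabla_iW\mid\mathcal F_i]$. Then $W-EW=\sum_i\mathcal P_iW$ is a sum of martingale differences. For Hilbert-valued $W$ and $q\ge2$, Burkholder's inequality gives
$$\|W-EW\|_q^2\le C_q\sum_i\|\nabla_iW\|_q^2 .\tag{17}$$
Also, $\mathcal P_iW$ integrates to zero over $e_i$, while $W'^{(i)}$ does not involve $e_i$. So for a bounded bilinear map $\mathcal B$ and square-integrable $W,W'$,
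$$E\,\mathcal B(W-EW,W')=\sum_iE\,\mathcal B(\mathcal P_iW,\nabla_iW').\tag{18}$$

Realise $\tilde Z_t=\sum_i\xi_{i,t}$ independently of $Z$. Here the sequences $(\xi_{i,t})_t$ are independent and centred Gaussian, with the covariances of $(\mathcal P_iZ_t)_t$. Then $\|\xi_{i,t}\|_{12}\le C\vartheta_{t-i}$.

Put $Z^x=\sqrt x\,Z+\sqrt{1-x}\,\tilde Z$. Call $Z^x-c\nabla_iZ$ an *intermediate process* when $x,c\in[0,1]$ and $i\in\mathbb Z$. Write $\partial_t$ for the derivative in $z_t\in H^2$. Derivatives are measured in multilinear operator norm.

**Lemma 6.** Let $f:(H^2)^T\to\mathbb R$ be $C^3$, with $r$-th derivative $O(1+|z|^{3r})$ for $r=1,2,3$. Suppose that $\|\partial_t\partial_{t'}\partial_{t''}f(Z')\|_{4/3}\le\Upsilon$ for all indices and all intermediate $Z'$. Then
$$|Ef(Z)-Ef(\tilde Z)|\le CT\Upsilon .$$

*Proof.* Gaussian integration by parts gives
$$2\frac d{dx}Ef(Z^x)=x^{-1/2}\sum_tE\,\partial_tf(Z^x)[Z_t]-\sum_{t,t'}\big\langle E\,\partial_t\partial_{t'}f(Z^x),\operatorname{Cov}(Z_t,Z_{t'})\big\rangle .$$
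Put $\Gamma_{itt'}=\mathcal P_iZ_t\otimes E[\nabla_iZ_{t'}\mid(e_j)_j]$. Apply (18) conditionally on $\tilde Z$, and then Taylor's formula. The first term becomes
$$\sum_{i,t,t'}E\big\langle\partial_t\partial_{t'}f(Z^x),\Gamma_{itt'}\big\rangle .$$
By Hölder's inequality, the error is at most $\Upsilon\sum_{t,i,t',t''}\vartheta_{t-i}\vartheta_{t'-i}\vartheta_{t''-i}\le CT\Upsilon$.

By (18), $\sum_iE\Gamma_{itt'}=\operatorname{Cov}(Z_t,Z_{t'})$. It remains to bound the sum of the terms $E\langle\partial_t\partial_{t'}f(Z^x),\Gamma_{itt'}-E\Gamma_{itt'}\rangle$. Another application of (18) bounds it by
$$C\Upsilon\sum_{i,j,t,t'}\|\nabla_j\Gamma_{itt'}\|_6 ,$$
where $\Gamma$ is measured in trace norm.

We have $\|\nabla_j\mathcal P_iZ_t\|_{12}\le2\min(\vartheta_{t-i},\vartheta_{t-j})$. The first bound is the triangle inequality. The second holds because conditional expectation given any set of innovations does not increase $\|\nabla_j\cdot\|_{12}$. The other factor of $\Gamma$ obeys the same bound with $t'$ in place of $t$. Hence
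$$\|\nabla_j\Gamma_{itt'}\|_6\le2\min(\vartheta_{t-i},\vartheta_{t-j})\,\vartheta_{t'-i}+2\vartheta_{t-i}\min(\vartheta_{t'-i},\vartheta_{t'-j}).$$
Since $\sum_{i,j}\min(\vartheta_i,\vartheta_j)\le2\sum_j(2|j|+1)\vartheta_j\le4\Theta$, the total is $O(T\Upsilon)$. Integrate over $x$. ∎

**Lemma 7.** Let $Q=Q^k$ and $\varrho=\|\Delta\|+n^{-1/2}$. At every intermediate process,
$$\|\partial_tQ\|_4\le C\Big(\sqrt{\frac mn}+\varrho\Big),\qquad\|\partial_t\partial_{t'}Q\|_6\le C\Big(\frac mn+\varrho\Big),\qquad\|\partial_t\partial_{t'}\partial_{t''}Q\|_{12}\le\frac Cn .$$

*Proof.* Treat $e_j$, its copies and $(\xi_{j,t})_t$ as one innovation. An intermediate process $Z'$ is centred and satisfies $\|\nabla_jZ'_t\|_{12}\le C\vartheta_{t-j}$. Write $\hat\Delta_h$ for $\hat\Delta^k_h$ evaluated at $Z'$, and put $\Gamma_h=\hat\Delta_h-E\hat\Delta_h$.

Since $\sum_t\|Z'_t-Z^x_t\|_{12}\le C$, the mean $E\hat\Delta_h$ differs from (1) by $O(1/n)$. So $\sum_h|E\hat\Delta_h|^2\le C\varrho^2$. The product rule and (17) give
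$$\|\nabla_j\Gamma_h\|_6\le\frac Cn\sum_{t=1}^T\vartheta_{t-j},\qquad\|\Gamma_h\|_6\le Cn^{-1/2}.\tag{19}$$

We have $\|\partial_t\hat\Delta_h\|_{12}\le C/n$. The second derivative $\partial_t\partial_{t'}\hat\Delta_h$ is $O(1/n)$, and for given $t,t'$ it is nonzero for at most four values of $h$. Third derivatives of $\hat\Delta_h$ vanish. The second and third bounds of the lemma now follow from the product rule.

The first bound needs cancellation. The gradient $\partial_tQ$ is a sum of four expressions
$$\sum_{h<m}c_h\,\mathcal B(\hat\Delta_h,Z'_{t(h)}).$$
Here $|c_h|\le4$, $t(h)=t\pm h\pm k$, and $\mathcal B$ applies $\hat\Delta_h$ or its adjoint to a component of $Z'_{t(h)}$. By (17) and Young's convolution inequality, the part containing $E\hat\Delta_h$ has $L^4$ norm at most $C\varrho$.

Let $W$ be the part containing $\Gamma_h$. By (18) and (19), $|EW|\le Cm/n$. Since $\hat\Delta_h$ is quadratic, $\nabla_j\hat\Delta_h$ equals its derivative at $\bar Z=(Z'+Z'^{(j)})/2$ in the direction $\nabla_jZ'$. Thus
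$$\nabla_jW=\sum_hc_h\,\mathcal B(\Gamma_h^{(j)},\nabla_jZ'_{t(h)})+\frac1n\sum_{t'=1}^TO_{jt'}\nabla_jZ'_{t'} .$$
The operator $O_{jt'}$ is a sum of four blocks of the form $\sum_hc'_h\,x_h\otimes y_h$ or $\big(\sum_hc'_h\langle x_h,y_h\rangle\big)\mathrm{Id}$. In these, $|c'_h|\le4$, $x_h$ is a component of $\bar Z_{t'\pm h\pm k}$, and $y_h$ is a component of $Z'_{t(h)}$.

By (17), $O_{jt'}-EO_{jt'}$ has operator norm at most $C\sqrt m$ in $L^6$. By (18), $\|EO_{jt'}\|_{\rm op}\le\nu_{t'}$, where $\nu_{t'}$ does not depend on $j$ and $\sum_{t'}\nu_{t'}\le Cm$. Therefore
$$\|\nabla_jW\|_4\le\frac C{\sqrt n}\sum_{h<m}\vartheta_{t(h)-j}+\frac Cn\sum_{t'=1}^T(\sqrt m+\nu_{t'})\,\vartheta_{t'-j}.$$
By Young's inequality, the squares of these bounds sum over $j$ to $O(m/n)$. Now (17) completes the proof. ∎

**Small signals: $\gamma\le\log^2T$.** This case includes $H_0$. Here $\varrho\le Cm^{1/4}n^{-1/2}\log T$. Condition on the shifts. By Lemma 7, the first three derivatives of $U_b$ are bounded by $Cn^{-1/2}$, $\eta n^{-1/2}$ and $\eta/n$ in the respective norms.

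Let $U=(U_0,\dots,U_B)$, and let $\tilde U$ be the same vector computed from $\tilde Z$. The chain rule and Lemma 6 give
$$|E\varphi(U)-E\varphi(\tilde U)|\le\eta\,[\varphi],\tag{20}$$
where $[\varphi]$ is the sum of the sup norms of the partial derivatives of $\varphi$ of orders one to three. Taking $f=Q^k$ in Lemma 6 also gives, for every value of $\gamma$,
$$|EQ^k(Z)-EQ^k(\tilde Z)|\le C.\tag{21}$$
These two bounds and Proposition 4 prove the central limit theorem in part (a).

Let $\mathcal R\subset\mathbb R^{B+1}$ be the rejection region at one scale, or its complement. Choose a mollified indicator $0\le\varphi\le1$ that equals one on $\mathcal R$ and vanishes at sup-distance more than $\epsilon$ from it. This can be done with $[\varphi]\le C(B/\epsilon)^3$. Membership in $\mathcal R$ depends only on the signs of the differences $x_0-x_b$. So (20) gives
$$P(U\in\mathcal R)\le P(\tilde U\in\mathcal R)+\sum_{b=1}^BP(|\tilde U_0-\tilde U_b|\le2\epsilon)+C\eta(B/\epsilon)^3 .$$
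Take $\epsilon=\eta^{1/4}$. The last term is negligible, and so is the sum, by Proposition 4(ii) and (iii).

Thus, at every scale, the rejection probability differs negligibly from the Gaussian one. Under a Gaussian null, Section 5 gives $p=1-\Phi(N_0)+o_P(1)$, so $E\psi_{m,w}\to\alpha$. By Theorem 1,
$$E\psi^*\le\#\mathcal M\,\Big(\frac1{B+1}+\eta\Big)\le\alpha+\eta .$$
This proves part (a). The power bounds of Section 5 used one scale at a time, so part (b) follows for small signals.

**Large signals: $\gamma>\log^2T$.** We have
$$\nabla_jQ^k=\int_0^1\sum_t\partial_tQ^k(Z-c\nabla_jZ)[\nabla_jZ_t]\,dc .$$
Lemma 7 and (17) give $\operatorname{Var}Q^k\le C(m+n\|\Delta\|^2)$. So, given the shifts, $\operatorname{Var}U_b\le C(1+\gamma/\sqrt m)$.

By (21) and Proposition 4, $EU_0\ge\gamma_w-\eta\gamma$. For $b\ge1$, the conditional mean of $U_b$ given the shifts has $L^1$ norm at most $\eta\gamma$. Since $\gamma_w\ge\gamma/3$ by (10), the inequalities of Chebyshev and Markov give
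$$P\Big(U_0\le\max_{b\ge1}U_b\Big)\le C(B+1)(\gamma^{-2}+\eta)\to0 .$$
This completes the proof of Theorem 3. ∎

## References

1. J. Besag and P. Clifford. Generalized Monte Carlo significance tests. *Biometrika* 76 (1989).
2. C. Butucea and R. Zgheib. Sharp minimax tests for large Toeplitz covariance matrices with repeated observations. arXiv:1506.01557.
3. S. Chatterjee. Fluctuations of eigenvalues and second order Poincaré inequalities. *Probab. Theory Related Fields* 143 (2009).
4. D. S. Coates and P. J. Diggle. Tests for comparing two estimated spectral densities. *J. Time Ser. Anal.* 7 (1986).
5. A. van Delft and H. Dette. Pivotal tests for relevant differences in the second order dynamics of functional time series. arXiv:2004.04724.
6. H. Dette and E. Paparoditis. Bootstrapping frequency domain tests in multivariate time series with an application to comparing spectral densities. *J. R. Stat. Soc. B* 71 (2009).
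7. P. J. Diggle and N. I. Fisher. Nonparametric comparison of cumulative periodograms. *Appl. Statist.* 40 (1991).
8. M. Eichler. Testing nonparametric and semiparametric hypotheses in vector stationary processes. *J. Multivariate Anal.* 99 (2008).
9. M. S. Ermakov. Minimax detection of a signal in Gaussian white noise. *Theory Probab. Appl.* 35 (1990).
10. M. S. Ermakov. A minimax test for hypotheses on a spectral density. *J. Math. Sci.* 68 (1994).
11. G. K. Golubev, M. Nussbaum and H. H. Zhou. Asymptotic equivalence of spectral density estimation and Gaussian white noise. *Ann. Statist.* 38 (2010).
12. K. D. Harris. A shift test for independence in generic time series. arXiv:2012.06862.
13. Yu. I. Ingster and I. A. Suslina. *Nonparametric Goodness-of-Fit Testing Under Gaussian Models*. Springer, 2003.
14. C. Jentsch and M. Pauly. Testing equality of spectral densities using randomization techniques. *Bernoulli* 21 (2015).
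15. A. Leucht, E. Paparoditis, D. Rademacher and T. Sapatinas. Testing equality of spectral density operators for functional processes. arXiv:2004.03412.
16. E. J. G. Pitman. A note on normal correlation. W. A. Morgan. A test for the significance of the difference between the two variances in a sample from a normal bivariate population. Both in *Biometrika* 31 (1939).
17. I. Nadin, T. Krivobokova and F. Enikeeva. Nonparametric two sample test of spectral densities. arXiv:2602.10774.
18. I. Nourdin, G. Peccati and G. Reinert. Second order Poincaré inequalities and CLTs on Wiener space. *J. Funct. Anal.* 257 (2009).
19. D. Rademacher, J.-P. Kreiss and E. Paparoditis. Frequency domain bootstrap for functional time series. arXiv:2608.25765.
20. A. Röllin. Stein's method in high dimensions with applications. *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013).
21. V. G. Spokoiny. Adaptive hypothesis testing using wavelets. *Ann. Statist.* 24 (1996).
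22. S. Tavakoli and V. M. Panaretos. Detecting and localizing differences in functional time series dynamics: a case study in molecular biophysics. *J. Amer. Statist. Assoc.* 111 (2016).
23. W. B. Wu. Nonlinear system theory: another look at dependence. *Proc. Natl. Acad. Sci. USA* 102 (2005).
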